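\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{Result}{\textbf{Main Result}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\var}{\operatorname{var}}
\numberwithin{equation}{section}

\begin{document}

\title{Periodic and non-periodic ground states in one dimension: the sharp decay threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Contreras proved that a generic H\"older potential on a full shift has a periodic ground state. We determine how far the H\"older condition can be relaxed. Let $\B_\omega$ be the Banach space of potentials whose $n$-th variation is $O(\omega(n))$. If $\omega(2n)/\omega(n)\to0$, we show that an open and dense set of potentials in $\B_\omega$ has a unique ground state, which is periodic. If $\omega(2n)/\omega(n)$ stays away from zero, as it does for every power law, we find an open set of potentials in $\B_\omega$ sharing one non-periodic ground state and having no other. We also construct a one-dimensional lattice gas with exponentially decaying interactions, each involving a fixed number of sites, whose unique ground state is non-periodic and stable under all small perturbations of any given finite range.
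\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Motivation and background}

Let $A$ be a finite alphabet containing the symbols $0$ and $1$. Let $\sigma$ be the left shift on $\Sigma=A^{\{0,1,2,\dots\}}$ and let $\M$ be the set of $\sigma$-invariant Borel probability measures. For a continuous potential $\phi:\Sigma\to\R$ put
\[
e(\phi):=\min_{\nu\in\M}\int\phi\,d\nu .
\]
A measure attaining the minimum is a \emph{ground state} of $\phi$. It is \emph{periodic} if it is carried by one periodic orbit. Ground states are the symbolic counterpart of Mather's action minimizing measures. When $\phi$ is the energy per site of a lattice gas on $\mathbb{Z}$, they are the translation invariant states of least energy density.

The regularity of $\phi$, or the decay of the interaction, is measured by
\[
\var_n\phi:=\sup\{|\phi(x)-\phi(y)|:\ x_i=y_i\ \text{for}\ 0\le i<n\},\qquad n\ge0.
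\]
A \emph{profile} is a non-increasing sequence $\omega(n)>0$, $n\geq 0$, which tends to zero. It defines the Banach space
\[
\B_\omega:=\{\phi:\ [\phi]_\omega<\infty\},\qquad
[\phi]_\omega:=\sup_{n\ge0}\frac{\var_n\phi}{\omega(n)},\qquad
\|\phi\|_\omega:=\|\phi\|_\infty+[\phi]_\omega .
\]
The profiles $\omega(n)=e^{-an}$ give the H\"older spaces.

Yuan and Hunt \cite{YH} conjectured that generic regular potentials over hyperbolic systems have periodic ground states. Contreras \cite{Con} proved this for H\"older potentials over expanding maps, and Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} treated general uniformly hyperbolic systems. Spaces with superexponentially decaying variations had been handled by Quas and Siefken \cite{QS}. Hao, Koval and Li \cite{HKL} recently showed that periodicity is also prevalent in the H\"older spaces. At the other extreme, ground states of generic continuous potentials are not periodic. Which amount of regularity produces periodicity is thus a basic question of ergodic optimization. We refer to \cite{Boc,Jen} for surveys and to Jiang, Li and Sun \cite{JLS} for recent work on Dini potentials. The counterexamples to generic periodicity found by Huang, Jenkinson, Xu and Zhang \cite{HJXZ1,HJXZ2} keep the Lipschitz class and change the shift space. Here we keep the full shift and change $\omega$.

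A closely related question belongs to the crystal problem of statistical mechanics: can a non-periodic ground state be stable under perturbations of the interaction \cite{Mie}? In one dimension every finite range interaction has a periodic ground state \cite{RS}. Rapidly decaying interactions can force the Thue--Morse measure \cite{GMRE} or a Sturmian measure \cite{EKM}. However, G\l odkowski and Mi\c{e}kisz \cite{GM} showed that in both cases arbitrarily small finite range perturbations destroy the ground state, as soon as the interaction decays like a sufficiently high power of the distance. To our knowledge, no stable example with rapid decay was known.

We answer both questions. The two regimes are the following.
\begin{itemize}
\item[\textbf{(R)}] \emph{Rapid decay}: $\omega(2n)/\omega(n)\to0$ as $n\to\infty$.
\item[\textbf{(D)}] \emph{Doubling}: $\inf_{n\ge1}\omega(2n)/\omega(n)>0$.
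\end{itemize}
We have three goals:
{\em
\begin{itemize}
\item to extend Contreras' theorem to all profiles satisfying (R);
\item to show that its conclusion is false for all profiles satisfying (D);
\item to give a rapidly decaying interaction with a stable non-periodic ground state.
\end{itemize}
}

\subsection{Statement of main results}

A measure $\mu$ is \emph{locked} at $\phi\in\B_\omega$ if it is the unique ground state of every potential in some neighborhood of $\phi$ in $\B_\omega$. Let $\mathcal{P}_\omega$ be the set of potentials at which some periodic measure is locked. This set is open.

\begin{Result}\label{rapid}
If $\omega$ satisfies (R), then $\mathcal{P}_\omega$ is dense in $\B_\omega$.
\end{Result}

One measure serves for all the remaining results. Write $\bar a=1-a$ and consider the substitution of length ten
\begin{equation}\label{subst}
\theta(a)=00000\,1\,a\,1\,\bar a\,1,\qquad a\in\{0,1\}.
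\end{equation}
Let $z=\theta(z)$ be its one-sided fixed point. A word is \emph{legal} if it occurs in $z$. For $x\in\Sigma$ let $\ell(x)\in\{0,1,\dots,\infty\}$ be the supremum of the lengths of the legal prefixes of $x$. We shall see that the subshift $X:=\{\ell=\infty\}$ has no periodic point and carries exactly one invariant probability measure $\mu_*$. Put $\omega(\infty):=0$.

\begin{Result}\label{slow}
If $\omega$ satisfies (D), then $\phi_*:=\omega\circ\ell$ belongs to $\B_\omega$, and the non-periodic measure $\mu_*$ is locked at $\phi_*$.
\end{Result}

Under (D), therefore, periodic ground states are neither dense nor prevalent. The two results combine into a criterion.

\begin{corollary}\label{iff}
Suppose that $\lim_{n\to\infty}\omega(2n)/\omega(n)$ exists. Then the potentials with a periodic ground state are dense in $\B_\omega$ if and only if this limit is zero.
\end{corollary}

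\begin{example}
Periodic ground states are generic for $\omega(n)=\exp(-n^\gamma)$ with any $\gamma>0$, and even when $\omega(n)=n^{-\log\log n}$ for large $n$. They are not dense for $\omega(n)=(1+n)^{-a}$, however large $a$ is.
\end{example}

The negative result passes to the circle.

\begin{corollary}\label{circle}
Let $a>0$ and $\varpi(t)=(a+1+\log(1/t))^{-a}$. In the Banach space of functions on $\R/\mathbb{Z}$ with modulus of continuity $O(\varpi)$, there is a non-empty open set of functions which have no periodic minimizing measure for the map $t\mapsto2t$.
\end{corollary}

We turn to lattice gases. Call a word of length $140$ \emph{allowed} if it is constant, legal, or obtained from a legal word by exchanging $0$ and $1$. Set
\begin{align*}
V_0&:=\{x:\ x_0x_1\cdots x_{139}\ \text{is not legal}\},\\
V_k&:=\{x:\ x_0\,x_{10^k}\,x_{2\cdot10^k}\cdots x_{139\cdot10^k}\ \text{is not allowed}\},\qquad k\ge1 .
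\end{align*}
For a summable sequence $J=(J_k)_{k\ge0}$ of positive numbers let
\[
\phi_J:=\sum_{k\ge0}J_k\mathbf{1}_{V_k}.
\]
This is the energy per site of a translation invariant $140$-body interaction, whose terms of diameter $139\cdot10^k$ have strength $J_k$.

\begin{Result}\label{gas}
The measure $\mu_*$ is the unique ground state of $\phi_J$, and it is stable in the following senses.
\begin{itemize}
\item[(1)] For every $J$ and every $m\ge1$ there is $\varepsilon>0$ such that $\mu_*$ is the unique ground state of $\phi_J+\psi$ whenever $\psi$ depends only on $x_0,\dots,x_{m-1}$ and $\|\psi\|_\infty<\varepsilon$.
\item[(2)] If $J_k=\exp(-a10^k)$ and $b>20a>0$, there is $\varepsilon>0$ such that $\mu_*$ is the unique ground state of $\phi_J+\psi$ whenever $\var_n\psi\le\varepsilon e^{-bn}$ for all $n\ge0$.
\end{itemize}
\end{Result}

\begin{remark}
In (1) the interaction may decay as fast as one likes, whereas finite range is impossible by \cite{RS}. In (2) the perturbations must decay faster than the interaction itself, by Contreras' theorem. We make no claim about pair interactions, or about oscillating profiles which satisfy neither (R) nor (D).
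\end{remark}

Let us indicate which ideas are borrowed. The proof of Main Result \ref{rapid} has two halves. The first shows that it suffices to find periodic orbits whose action is smaller than any power of the period. It adapts the penalization of \cite{YH,Con} and the orbit halving of \cite{HLMXZ} (see also \cite{Boc2}) to non-exponential profiles. In the H\"older case such orbits come from the closing lemma of Bressaud and Quas \cite{BQ}. That lemma gives period $e^{o(n)}$ at precision $n$, which is too weak for general profiles satisfying (R).

The second half replaces the closing lemma. We first perturb the potential by an entropy functional, in the spirit of smooth variational principles \cite{BP}. All nearly minimizing measures then have nearly the same word frequencies, and a count of paths shows that this forces the required periodic orbits to exist. Generic smallness of entropy goes back to Morris \cite{Mor}, and a related comparison of word frequencies is used in \cite{HKL}.

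Main Results \ref{slow} and \ref{gas} rest on the fact that every locally constant function on $X$ is cohomologous to a constant. This is a known property of proper substitutions whose matrix has rank one; see \cite{DHS}. What we need is a quantitative form of it, valid for measures that are not carried by $X$ (Proposition \ref{key}).

\subsection{Notation and Terminology}

$\bullet$ $|w|$ is the length of a word $w$, $[w]$ is the cylinder of sequences beginning with $w$, and $w^\infty=www\cdots$. The word $w$ is \emph{primitive} if $w^\infty$ has least period $|w|$. The invariant probability measure on the orbit of $w^\infty$ is $\nu_w$.\\[2mm]
$\bullet$ $S_t\phi=\sum_{i=0}^{t-1}\phi\circ\sigma^i$, and $\operatorname{osc}\phi=\var_0\phi$.\\[2mm]
$\bullet$ For $\mu,\nu\in\M$ we put $\|\nu-\mu\|_m=\sum_{w\in A^m}|\nu[w]-\mu[w]|$.\\[2mm]
$\bullet$ $\Omega_t(n)=\sum_{j=1}^{t}\omega(n+j)$ and $\Omega(n)=\sum_{j=1}^{\infty}\omega(n+j)$.

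\medskip
\noindent{\em Outline of the paper}

\medskip
Section 2 collects elementary facts about profiles and subactions. Section 3 studies the subshift $X$. The main results and Corollary \ref{circle} are proved in Section 4.

\section{Preliminaries}

Throughout this section $\omega$ satisfies (R).

\subsection{Rapidly decaying profiles}

Given $K>0$, we have $\omega(2s)\le2^{-K}\omega(s)$ for all large $s$. Iterating this and using monotonicity, we find $C_K$ such that $\omega(t)\le C_K(n/t)^K\omega(n)$ for all $t\ge n\ge1$. Summation gives
\begin{equation}\label{tail}
\Omega(t)\le C_2\,\frac{n^2\omega(n)}{t}\qquad(t\ge n\ge1),
\end{equation}
and
\begin{equation}\label{superpoly}
\lim_{n\to\infty}n^K\Omega(n)=0\qquad\text{for every }K.
\end{equation}

\subsection{Actions and subactions}

Fix $\phi\in\B_\omega$ and put $M:=[\phi]_\omega+1$. The \emph{action} of a non-empty word $w$ is
\[
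\Act_\phi(w):=S_{|w|}\phi(w^\infty)-|w|\,e(\phi)\ \ge0 .
\]
The next lemma is the standard subaction lemma of weak KAM theory and ergodic optimization \cite{Bou,CLT}. We include the proof to fix the modulus.

\begin{lemma}\label{sub}
There is a function $u$ with $\var_nu\le M\Omega(n)$ for all $n\geq0$ such that
\[
F:=\phi-e(\phi)+u-u\circ\sigma\ \ge\ 0.
\]
Moreover $\var_{n+1}F\le2M\Omega(n)$, and $F=0$ almost everywhere for each ground state of $\phi$.
\end{lemma}

\begin{proof}
Let $u(x):=\inf\{S_k\phi(y)-k\,e(\phi):\ k\ge0,\ \sigma^ky=x\}$. Comparing $y$ with $(y_0\cdots y_{k-1})^\infty$ shows that $u\ge-M\Omega(0)$. Attaching the same prefix to two points which agree in $n$ places shows that $\var_nu\le M\Omega(n)$. The definition gives $u(\sigma x)\le u(x)+\phi(x)-e(\phi)$, that is, $F\ge0$. Finally,
\[
\var_{n+1}F\le M\omega(n+1)+M\Omega(n+1)+M\Omega(n)=2M\Omega(n),
\]
and $\int F\,d\nu=\int\phi\,d\nu-e(\phi)$ for every $\nu\in\M$.
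\end{proof}

\section{The subshift $X$}

\subsection{Word frequencies}

By \eqref{subst}, the word $00000$ occurs in $z$ exactly at the multiples of $10$. Hence every legal word of length $14$ contains it. The words $000000$ and $1111$ are not legal.

\begin{lemma}\label{phase}
If a word of length at least $2\cdot10^n-1$ occurs in $z$ at positions $i$ and $j$, then $i\equiv j\pmod{10^n}$. In particular, $X$ has no periodic point.
\end{lemma}

\begin{proof}
The case $n=0$ is trivial. For $n\ge1$ the word contains $00000$, so $i\equiv j\pmod{10}$. It also contains at least $2\cdot10^{n-1}-1$ complete blocks $\theta(a)$. Since $z=\theta(z)$ and $\theta(0)\ne\theta(1)$, one word of length $2\cdot10^{n-1}-1$ occurs in $z$ at both $\lceil i/10\rceil$ and $\lceil j/10\rceil$. By induction these positions are congruent modulo $10^{n-1}$, and the first assertion follows. It implies that the period of a periodic point of $X$ would be divisible by every power of $10$.
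\end{proof}

For $m\ge1$ let $n(m)$ be the least $n\ge1$ with $m\le5\cdot10^{n-1}$. Then
\begin{equation}\label{nm}
10^{n(m)}<20m .
\end{equation}

\begin{proposition}\label{key}
The subshift $X$ carries exactly one invariant probability measure $\mu_*$. If $f:\Sigma\to\R$ depends only on the first $m$ symbols, then for every $\nu\in\M$,
\[
\Big|\int f\,d\nu-\int f\,d\mu_*\Big|
\le\operatorname{osc}(f)\,\nu\big\{\ell<40\cdot10^{n(m)}\big\}
\le\operatorname{osc}(f)\,\nu\{\ell<800m\}.
\]
\end{proposition}

\begin{proof}
Put $n=n(m)$ and $q=10^{n+1}$.

\medskip
\noindent Step 1: All blocks of length $q$ give the same sum.
Both $\theta^n(0)$ and $\theta^n(1)$ begin with $\theta^{n-1}(00000)$, which has length at least $m$. So if $x$ begins with $\theta^n(a)\theta^n(b)$, the sum $S_{10^n}f(x)$ is a number $s(a)$ depending only on $a$. Each of $\theta(0)$ and $\theta(1)$ has six zeros and four ones. Hence
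\[
S_qf(x)=6s(0)+4s(1)=:q\bar f
\]
whenever $x$ begins with a word $\theta^{n+1}(a)\theta^{n+1}(b)$. Let $g:=f-\bar f$. Since $\bar f$ is an average of values of $f$, we have $|g|\le\operatorname{osc}f$.

\medskip
\noindent Step 2: A tower.
Let $B$ be the set of $x$ whose first $3q$ symbols occur in $z$ at a multiple of $q$. By Step 1, $S_qg=0$ on $B$. Put
\[
N:=\sum_{j=0}^{q-1}\mathbf{1}_B\circ\sigma^j .
\]
Suppose that $\sigma^jx$ and $\sigma^{j'}x$ lie in $B$ with $0<j'-j<q$. Then the word of length $2q$ at position $j'$ of $x$ occurs in $z$ at positions congruent to $j'-j$ and to $0$ modulo $q$. This contradicts Lemma \ref{phase}. Thus $N\le1$ on all of $\Sigma$. If $\ell(x)\ge4q$, then $N(x)=1$.

\medskip
\noindent Step 3: Integration.
By the invariance of $\nu$,
\[
0=\int\mathbf{1}_B\,S_qg\,d\nu
=\sum_{i=0}^{q-1}\int(\mathbf{1}_B\circ\sigma^{q-1-i})\,(g\circ\sigma^{q-1})\,d\nu
=\int N\,(g\circ\sigma^{q-1})\,d\nu .
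\]
Therefore
\[
\Big|\int f\,d\nu-\bar f\Big|=\Big|\int(1-N)\,(g\circ\sigma^{q-1})\,d\nu\Big|\le\operatorname{osc}(f)\,\nu\{\ell<4q\}.
\]
In particular, every invariant probability measure on the non-empty subshift $X$ gives $f$ the mean $\bar f$. As $f$ is arbitrary, there is exactly one such measure. The stated inequalities now follow from the last display and \eqref{nm}.
\end{proof}

\subsection{Detecting illegal words along progressions}

\begin{lemma}\label{detect}
The sets $V_k$ are disjoint from $X$. For every $\nu\in\M$ and $n\ge0$,
\[
\nu\{\ell<40\cdot10^n\}\le142\cdot10^n\sum_{k=0}^n\nu(V_k).
\]
\end{lemma}

\begin{proof}
Write $i=10^kj+i_0$ with $0\le i_0<10^k$. Since $z=\theta^k(z)$, we have $z_{i+10^kt}=\tau(z_{j+t})$, where $\tau(a)$ is the symbol of $\theta^k(a)$ at position $i_0$. A map $\tau:\{0,1\}\to\{0,1\}$ is constant, the identity or the exchange. This proves the first assertion.

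Say that a finite word $y$ with $|y|\ge140$ has property $P_n$ if its subwords of length $140$ are legal and, for $1\le k\le n$, every word of length $140$ read in $y$ along a progression of step $10^k$ is allowed.

Suppose that $y$ has $P_n$ with $n\ge1$. Then $00000$ occurs in $y$ at one of the first ten positions. From there on $y$ splits into blocks, because its subwords of length $20$ are legal. So $y=\alpha\,\theta(y')\,\beta$ with $|\alpha|,|\beta|\le9$. We claim that $y'$ has $P_{n-1}$, provided $|y'|\ge140$.

The word $y'$ can be read in $y$ along a progression of step $10$. Hence all words of length $140$ read in $y'$ with step $10^k$, $0\le k\le n-1$, are allowed. Let $v$ be a subword of $y'$ of length $14$. The word $\theta(v)$ is legal and begins with $00000$, so it occurs in $z$ at a multiple of $10$. Thus $v$ is legal. It follows that every subword of $y'$ of length $140$ contains both $00000$ and $1$. Such a word is not constant, and its exchange contains $1111$ and is not legal. Being allowed, it is legal. This proves the claim.

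Now let $x$ satisfy $\sigma^ix\notin V_k$ for all $0\le i<142\cdot10^n$ and $0\le k\le n$. Its prefix $y$ of length $142\cdot10^n$ has $P_n$. Applying the claim repeatedly, we obtain for each $k\le n$ a decomposition
\[
y=\alpha_k\,\theta^k(y^{(k)})\,\beta_k,\qquad|\alpha_k|,|\beta_k|<10^k,
\]
in which $|y^{(k)}|\ge142\cdot10^{n-k}-2\ge140$ and $y^{(k)}$ has $P_{n-k}$. The first $140$ symbols of $y^{(n)}$ form a legal word. Its image under $\theta^n$ is legal and covers the positions from $10^n$ to $41\cdot10^n$ of $x$. Hence $\ell(\sigma^{10^n}x)\ge40\cdot10^n$. The invariance of $\nu$ and a union bound finish the proof.
\end{proof}

\section{Proofs of Main Results}

\subsection{Proof of Main Result \ref{rapid}}

In this subsection $\omega$ satisfies (R). Let $w$ be a primitive word of length $T$. If $T\ge2$, let $r(w)$ be the length of the longest common prefix of two distinct points of the orbit of $w^\infty$. If $T=1$, let $r(w)=0$. In both cases $r(w)<T$.

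\begin{lemma}\label{lock}
For every $\phi\in\B_\omega$ and $\varepsilon>0$ there is $\eta>0$ with the following property. If a primitive word $w$ satisfies
\begin{equation}\label{good}
\Act_\phi(w)\le\eta\,\Omega_{|w|}(r(w)),
\end{equation}
then the distance from $\phi$ to $\mathcal{P}_\omega$ is at most $\varepsilon(1+\omega(0))$.
\end{lemma}

\begin{proof}
Let $M$, $u$, $F$ be as in Lemma \ref{sub}. Choose an integer $K\ge3$ with $8MC_2/(K-1)\le\varepsilon/4$, and put $\eta:=\varepsilon/(4K)$. Let $w$ satisfy \eqref{good}. Write
\[
T=|w|,\qquad r=r(w),\qquad a=\Act_\phi(w)/T=\int F\,d\nu_w .
\]
Let $\ell_w(x)\le\infty$ be the greatest length of a common prefix of $x$ and a point of the orbit of $w^\infty$, and put $\chi:=\omega\circ\ell_w$. If $x$ and $y$ agree in the first $n$ places, then $\ell_w(x)$ and $\ell_w(y)$ are equal or both at least $n$. Hence $[\chi]_\omega\le1$ and $\|\chi\|_\omega\le1+\omega(0)$. We show that $\nu_w$ is locked at $\phi+\varepsilon\chi$.

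\medskip
\noindent Step 1: Cutting orbits into runs.
Let $y$ be a point with $\ell_w(y)<\infty$, and define $t=t(y):=\max\{1,\ell_w(y)-r\}$. Suppose $\ell_w(y)>r$, and let $p$ be a point of the periodic orbit whose common prefix with $y$ has length $r+t$. For $0\le i<t$, the common prefix of $\sigma^iy$ and $\sigma^ip$ has length $r+t-i>r$. By the definition of $r$, no other point of the orbit shares more than $r$ initial symbols with $\sigma^iy$. So $\ell_w(\sigma^iy)=r+t-i$. In this case, and trivially also when $\ell_w(y)\le r$, we get
\begin{equation}\label{penalty}
S_t\chi(y)\ge\Omega_t(r).
\end{equation}
We call $y,\sigma y,\dots,\sigma^{t-1}y$ the \emph{run} starting at $y$.

\medskip
\noindent Step 2: Every run satisfies
\begin{equation}\label{run}
S_tF(y)+\frac\varepsilon2\,\Omega_t(r)\ge ta .
\end{equation}
Suppose first that $t\le KT$. Since $\Omega_t(r)/t$ is non-increasing in $t$, condition \eqref{good} gives
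\[
\frac\varepsilon2\cdot\frac{\Omega_t(r)}{t}\ge\frac\varepsilon2\cdot\frac{\Omega_{KT}(r)}{KT}\ge\eta\,\frac{\Omega_T(r)}{T}\ge a .
\]
As $F\ge0$, this proves \eqref{run}.

Suppose now that $t>KT$. Write $t=kT+s$ with $(K-1)T\le s<KT$. The points $y$ and $p$ agree in $r+t$ places, and $y$ and $\sigma^{kT}y$ agree in $r+s$ places. Therefore
\begin{align*}
S_tF(y)\ge S_{kT}F(y)&=S_{kT}\phi(y)-kT\,e(\phi)+u(y)-u(\sigma^{kT}y)\\
&\ge k\Act_\phi(w)-2M\Omega(s).
\end{align*}
We have $k\Act_\phi(w)=ta-sa$ and $sa\le K\Act_\phi(w)\le\frac\varepsilon4\Omega_T(r)$. Also $T\omega(2T)\le\Omega_T(r)$, because $r<T$. So \eqref{tail} with $n=2T$ yields
\[
2M\Omega(s)\le\frac{8MC_2}{K-1}\,T\omega(2T)\le\frac\varepsilon4\,\Omega_T(r).
\]
Since $\Omega_T(r)\le\Omega_t(r)$, we obtain \eqref{run}.

\medskip
\noindent Step 3: Locking.
Let $\psi\in\B_\omega$. Comparing $y$ with $p$, and removing complete periods from the sum along $p$, we find
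\begin{equation}\label{runpsi}
\Big|S_t\psi(y)-t\int\psi\,d\nu_w\Big|\le[\psi]_\omega\big(\Omega_t(r)+T\omega(0)\big)\le C_w[\psi]_\omega\,\Omega_t(r),
\end{equation}
where $C_w:=1+T\omega(0)/\omega(r+1)$. This also holds when $\ell_w(y)\le r$, since then $t=1$.

Let $\nu\ne\nu_w$ be ergodic. Almost every orbit avoids the orbit of $w^\infty$, and so it is a succession of runs. We add \eqref{penalty}, \eqref{run} and \eqref{runpsi} over these runs and apply the ergodic theorem. The result is
\[
\int(\phi+\varepsilon\chi+\psi)\,d(\nu-\nu_w)\ge\Big(\frac\varepsilon2-C_w[\psi]_\omega\Big)\int\chi\,d\nu .
\]
By ergodic decomposition this holds for all $\nu\in\M$. The right side is positive if $\nu\ne\nu_w$ and $[\psi]_\omega<\varepsilon/(2C_w)$.
\end{proof}

\begin{proposition}\label{lower}
If $\phi\in\B_\omega$ is not in the closure of $\mathcal{P}_\omega$, there are $c,\kappa>0$ such that
\begin{equation}\label{poly}
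\Act_\phi(w)\ge c\,|w|^{-\kappa}\qquad\text{for every non-empty word }w.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lock} there is $\eta>0$ for which no primitive word satisfies \eqref{good}. Put $c:=\eta\omega(1)$ and $2^\kappa:=1+2M/\eta$. We argue by induction on $T=|w|$. For $T=1$, the failure of \eqref{good} gives \eqref{poly}. If $w=v^k$ with $k\ge2$, then $\Act_\phi(w)=k\Act_\phi(v)$, and \eqref{poly} for $v$ implies \eqref{poly} for $w$.

Let $w$ be primitive with $T\ge2$, and let $r=r(w)$. After a cyclic permutation we may write $w=w'w''$, with $w'$ and $w''$ non-empty, so that $(w'w'')^\infty$ and $(w''w')^\infty$ agree in the first $r$ places. Then $(w')^\infty$ agrees with $(w'w'')^\infty$ in the first $|w'|+r$ places, and $(w'')^\infty$ agrees with $(w''w')^\infty$ in the first $|w''|+r$ places. Hence
\[
\Act_\phi(w')+\Act_\phi(w'')\le\Act_\phi(w)+2M\Omega_T(r)\le2^\kappa\Act_\phi(w).
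\]
Both actions on the left are non-negative, and one of the two words has length at most $T/2$. So $2^\kappa\Act_\phi(w)\ge c(T/2)^{-\kappa}$, which is \eqref{poly}.
\end{proof}

It remains to find a dense set of potentials violating \eqref{poly}. We call $\phi\in\B_\omega$ \emph{stiff} if there are $\mu\in\M$ and $\delta>0$ such that
\begin{equation}\label{stiff}
\int\phi\,d(\nu-\mu)\ge\delta\,\frac{\omega(m)}{(m+1)^3}\,\|\nu-\mu\|_{m+1}^2
\qquad\text{for all }\nu\in\M,\ m\ge0 .
\end{equation}
The measure $\mu$ is then the ground state of $\phi$.

\begin{lemma}\label{dense}
Stiff potentials are dense in $\B_\omega$.
\end{lemma}

\begin{proof}
For $k\ge1$ and $s\in[0,1]$ put
\[
\rho_k(s):=(s+|A|^{-k})\log(s+|A|^{-k}),\qquad
\mathcal{H}_k(\nu):=\sum_{w\in A^k}\rho_k(\nu[w]).
\]
There is a constant $C$, depending only on $|A|$, such that $|\rho_k'|\le Ck$ and $|\mathcal{H}_k|\le Ck$. Along the segment $\mu_s=\mu+s(\nu-\mu)$, the Cauchy--Schwarz inequality gives
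\[
\frac{d^2}{ds^2}\mathcal{H}_k(\mu_s)=\sum_{w\in A^k}\frac{(\nu[w]-\mu[w])^2}{\mu_s[w]+|A|^{-k}}\ge\frac12\|\nu-\mu\|_k^2 .
\]
Thus
\begin{equation}\label{convex}
\mathcal{H}_k(\nu)-\mathcal{H}_k(\mu)\ge\sum_{w\in A^k}\rho_k'(\mu[w])\,(\nu[w]-\mu[w])+\frac14\|\nu-\mu\|_k^2 .
\end{equation}

Let $\phi\in\B_\omega$ and $\delta>0$, and put $\lambda_k:=4\delta\,\omega(k-1)k^{-3}$. The function
\[
\nu\mapsto\int\phi\,d\nu-\sum_{k\ge1}\lambda_k\mathcal{H}_k(\nu)
\]
is continuous on the compact set $\M$. Let $\mu$ be a point where it is minimal, and define
\[
\psi(x):=-\sum_{k\ge1}\lambda_k\,\rho_k'\big(\mu[x_0\cdots x_{k-1}]\big).
\]
Then $\|\psi\|_\infty\le8C\delta\,\omega(0)$ and
\[
\var_n\psi\le\sum_{k>n}2Ck\lambda_k\le16C\delta\,\omega(n).
\]
So $\|\psi\|_\omega=O(\delta)$. The minimality of $\mu$ and \eqref{convex} give
\[
\int(\phi+\psi)\,d(\nu-\mu)\ge\frac14\sum_{k\ge1}\lambda_k\|\nu-\mu\|_k^2 .
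\]
Keeping only the term $k=m+1$, we see that $\phi+\psi$ is stiff.
\end{proof}

\begin{proposition}\label{short}
A stiff potential does not satisfy \eqref{poly} for any $c,\kappa>0$.
\end{proposition}

\begin{proof}
Suppose that $\phi$ satisfies both \eqref{poly} and \eqref{stiff}. Let $M$ and $F$ be as in Lemma \ref{sub}. A word of length greater than $n$ is called \emph{$n$-admissible} if $\mu[v]>0$ for each of its subwords $v$ of length $n+1$. It is then $m$-admissible for every $m\le n$. By Lemma \ref{sub},
\begin{equation}\label{Fsmall}
F\le2M\Omega(n)\quad\text{on }[v],\qquad\text{whenever }|v|=n+1\text{ and }\mu[v]>0 .
\end{equation}

\medskip
\noindent Step 1: Repetitions are far apart.
Suppose that a word of length $m\geq1$ occurs at positions $i$ and $i+T$ of an $m$-admissible word $y$, where $T\geq1$. Let $w=y_i\cdots y_{i+T-1}$. Every subword of $w^\infty$ of length $m+1$ occurs in $y$. By \eqref{poly} and \eqref{Fsmall},
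\[
cT^{-\kappa}\le\Act_\phi(w)=S_TF(w^\infty)\le2MT\,\Omega(m).
\]
Therefore
\begin{equation}\label{girth}
T\ge q(m):=\Big(\frac{c}{2M\Omega(m)}\Big)^{1/(\kappa+1)} .
\end{equation}

\medskip
\noindent Step 2: Choice of two scales.
By \eqref{girth} and the ergodic theorem, $\mu[v]\le1/q(n)$ for every word $v$ of length $n$. Hence
\[
H_n:=-\sum_{v\in A^n}\mu[v]\log\mu[v]\ge\log q(n)\longrightarrow\infty .
\]
Since $\sum n^{-2}<\infty$, there are infinitely many $n$ with
\begin{equation}\label{ent}
H_{n+1}-H_n\ge n^{-2}.
\end{equation}
Take such an $n$, sufficiently large for what follows. Put $b:=n^4$ and $L:=5(\kappa+1)$. Let $m$ be the least non-negative integer with $\Omega(m)\le n^{-L}$. For large $n$ we have $1\le m\le n$, by \eqref{superpoly}. Moreover $q(m)$ is at least a fixed multiple of $n^5$, so that
\begin{equation}\label{qm}
q(m)>n+b .
\end{equation}

\medskip
\noindent Step 3: Many independent choices.
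Consider the stationary $n$-step Markov measure which agrees with $\mu$ on cylinders of length $n+1$. For $t\geq1$ its distribution on words of length $n+t$ is carried by $n$-admissible words and has entropy $H_n+t(H_{n+1}-H_n)$. By \eqref{ent}, for each integer $I\ge1$ there are at least $e^{In^2}$ words of length $n+Ib$ which are $n$-admissible.

The \emph{skeleton} of such a word is the list of its subwords of length $n$ at the positions $0,b,\dots,Ib$. There are at most $|A|^{2In}$ skeletons. If $n^2-2n\log|A|\ge1$, some skeleton is shared by at least $e^I$ of our words. Fix this skeleton.

For $1\le j\le I$ let $\mathcal{C}_j$ be the set of $n$-admissible words of length $n+b$ which begin with the entry of the skeleton at $(j-1)b$ and end with its entry at $jb$. Gluing along the overlaps of length $n$ identifies $\mathcal{C}_1\times\dots\times\mathcal{C}_I$ with the set of $n$-admissible words having the given skeleton. So $\prod_j|\mathcal{C}_j|\ge e^I$, while $|\mathcal{C}_j|\le|A|^b$. It follows that
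\begin{equation}\label{many}
\#\{j:\ |\mathcal{C}_j|\ge2\}\ge\frac{I}{b\log|A|}.
\end{equation}

\medskip
\noindent Step 4: Every choice changes the frequencies of words of length $m+1$.
Let $P\ne P'$ belong to the same $\mathcal{C}_j$. Their first $n\ge m$ symbols agree. At the first place where they differ, $P$ therefore contains a word $va$ and $P'$ contains $va'$, with $|v|=m$ and $a\ne a'$. By \eqref{girth} and \eqref{qm}, the word $v$ occurs only once in $P'$. Hence $va$ occurs in $P$ and does not occur in $P'$.

For $\xi:A^{m+1}\to\{-1,1\}$ put
\[
\xi(P):=\sum_{i=0}^{b-1}\xi(P_i\cdots P_{i+m}).
\]
The subwords omitted from this sum lie in the last $n$ symbols, which are common to $P$ and $P'$. So $\xi(P)-\xi(P')$ is an integer combination of the values of $\xi$, in which $\xi(va)$ has a non-zero coefficient. If the values of $\xi$ are independent fair signs, then $\mathbb{E}\,|\xi(P)-\xi(P')|\ge1$. By \eqref{many}, there is a choice of $\xi$ for which
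\[
\sum_{j=1}^I\Big(\max_{P\in\mathcal{C}_j}\xi(P)-\min_{P\in\mathcal{C}_j}\xi(P)\Big)\ge\frac{I}{b\log|A|}.
\]
Glue the maximizers into a word $y_I^+$ and the minimizers into a word $y_I^-$.

Keep $n$ fixed and let $I\to\infty$ along a subsequence on which $\xi$ is the same and the periodic measures $\nu_{y_I^\pm}$ converge. The limits $\nu^\pm\in\M$ satisfy
\[
\|\nu^+-\nu^-\|_{m+1}\ge\int\xi(x_0\cdots x_m)\,d(\nu^+-\nu^-)\ge\frac{1}{b^2\log|A|}.
\]
Closing $y_I^\pm$ into a periodic orbit creates at most $n$ new subwords of length $n+1$ per period. So $\nu^\pm$ charge only those cylinders of length $n+1$ which $\mu$ charges. By \eqref{Fsmall},
\[
\int\phi\,d(\nu^\pm-\mu)=\int F\,d\nu^\pm\le2M\Omega(n).
\]

\medskip
\noindent Step 5: Contradiction.
One of the two measures $\nu^\pm$ satisfies $\|\nu^\pm-\mu\|_{m+1}\ge(2n^8\log|A|)^{-1}$. Inserting it in \eqref{stiff} gives $\omega(m)\le Cn^{19}\Omega(n)$, with $C$ independent of $n$. By the minimality of $m$,
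\[
n^{-L}<\Omega(m-1)\le n\,\omega(m)+\Omega(n)\le(C+1)\,n^{20}\,\Omega(n).
\]
This holds for infinitely many $n$, which contradicts \eqref{superpoly}.
\end{proof}

By Propositions \ref{lower} and \ref{short}, every stiff potential lies in the closure of $\mathcal{P}_\omega$. By Lemma \ref{dense}, that closure is all of $\B_\omega$. This proves Main Result \ref{rapid}.

\subsection{Proof of Main Result \ref{slow}}

Assume (D). If $x$ and $y$ agree in the first $n$ places, then $\ell(x)$ and $\ell(y)$ are equal or both at least $n$. Hence $[\phi_*]_\omega\le1$. The function $\phi_*$ is non-negative and vanishes exactly on $X$. By Proposition \ref{key}, $\int\phi_*\,d\nu>0$ for every $\nu\in\M$ other than $\mu_*$.

Condition (D) provides a constant $D$ such that
\[
\omega(m-1)\le D\,\omega(800m)\qquad\text{for all }m\ge1 .
\]

\begin{lemma}\label{dominate}
For every $\psi\in\B_\omega$ and $\nu\in\M$,
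\[
\Big|\int\psi\,d(\nu-\mu_*)\Big|\le8D\,[\psi]_\omega\int\phi_*\,d\nu .
\]
\end{lemma}

\begin{proof}
For $k\ge0$ let $m_k$ be the least $m\ge0$ with $\omega(m)\le2^{-k}\omega(0)$. The sequence $(m_k)$ is non-decreasing and tends to infinity, $m_0=0$, and $m_k\ge1$ for $k\ge1$. Put
\[
\psi_k(x):=\psi(x_0\cdots x_{m_k-1}000\cdots),\qquad f_k:=\psi_k-\psi_{k-1}.
\]
Then $\psi_0$ is constant and $\psi=\psi_0+\sum_{k\ge1}f_k$ uniformly. The function $f_k$ depends only on the first $m_k$ symbols, and
\[
\operatorname{osc}f_k\le2\var_{m_{k-1}}\psi\le2^{2-k}\omega(0)[\psi]_\omega .
\]
By Proposition \ref{key},
\[
\Big|\int\psi\,d(\nu-\mu_*)\Big|\le[\psi]_\omega\int\sum_{k\ge1:\ 800m_k>\ell(x)}2^{2-k}\omega(0)\ d\nu(x).
\]
The sum is empty when $\ell(x)=\infty$. Otherwise let $k$ be its first index. Then the sum equals $8\cdot2^{-k}\omega(0)$, and
\[
2^{-k}\omega(0)<\omega(m_k-1)\le D\,\omega(800m_k)\le D\,\omega(\ell(x))=D\phi_*(x).\qedhere
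\]
\end{proof}

If $[\psi]_\omega<1/(8D)$ and $\nu\ne\mu_*$, Lemma \ref{dominate} gives
\[
\int(\phi_*+\psi)\,d(\nu-\mu_*)\ge\big(1-8D[\psi]_\omega\big)\int\phi_*\,d\nu>0 .
\]
So $\mu_*$ is locked at $\phi_*$. It is not periodic, by Lemma \ref{phase}. This proves Main Result \ref{slow}.

\begin{proof}[Proof of Corollary \ref{circle}]
Take $A=\{0,1\}$ and let $\pi:\Sigma\to\R/\mathbb{Z}$ be the binary expansion map. The profile $\omega(n):=\varpi(2^{-n})$ satisfies (D), and $g\mapsto g\circ\pi$ is a bounded map from the space in the statement into $\B_\omega$. With $\varpi(0)=0$, the function $\varpi$ is increasing and concave on $[0,1]$. Hence $g_*:=\varpi(\operatorname{dist}(\cdot,\pi X))$ belongs to that space.

No legal word contains six equal consecutive symbols. So for $y\in X$, the point $\pi y$ is at distance at least $2^{-n-6}$ from both ends of the dyadic interval $\pi[y_0\cdots y_{n-1}]$. Taking $n=\ell(x)+1$, we obtain $\operatorname{dist}(\pi x,\pi X)\ge2^{-\ell(x)-7}$ for every $x\notin X$. Thus $g_*\circ\pi$ vanishes on $X$, and $g_*\circ\pi\ge c\,\phi_*$ for some $c>0$.

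By Lemma \ref{dominate}, $\mu_*$ is the unique ground state of $g\circ\pi$ for all $g$ near $g_*$. Every invariant measure of the doubling map lifts to $\M$, so $\pi_*\mu_*$ is the unique minimizing measure of each such $g$. It has no atoms, because $\mu_*$ has none and $\pi$ is finite-to-one. In particular it is not periodic.
\end{proof}

\subsection{Proof of Main Result \ref{gas}}

By Lemma \ref{detect}, $\int\phi_J\,d\mu_*=0$. For $m\ge1$ put
\[
\Gamma_m:=\frac{2840\,m}{\min\{J_k:\ 0\le k\le n(m)\}} .
\]
Let $f$ depend only on the first $m$ symbols. Proposition \ref{key}, Lemma \ref{detect} and \eqref{nm} give
\begin{equation}\label{gasineq}
\Big|\int f\,d(\nu-\mu_*)\Big|\le\Gamma_m\operatorname{osc}(f)\int\phi_J\,d\nu\qquad\text{for all }\nu\in\M .
\end{equation}
In particular $\int\phi_J\,d\nu>0$ whenever $\nu\ne\mu_*$. So $\mu_*$ is the unique ground state of $\phi_J$.

(1) Take $\varepsilon=1/(2\Gamma_m)$. Then $\Gamma_m\operatorname{osc}\psi<1$. By \eqref{gasineq}, $\int(\phi_J+\psi)\,d(\nu-\mu_*)>0$ for every $\nu\ne\mu_*$.

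(2) Here $\Gamma_m\le2840\,m\,e^{20am}$, by \eqref{nm}. Put $\psi_m(x):=\psi(x_0\cdots x_{m-1}000\cdots)$. The difference $\psi_m-\psi_{m-1}$ depends only on the first $m$ symbols and has oscillation at most $2\varepsilon e^{-b(m-1)}$. Summing \eqref{gasineq} over $m\ge1$, we obtain
\[
\Big|\int\psi\,d(\nu-\mu_*)\Big|\le5680\,\varepsilon\,e^{b}\Big(\sum_{m\ge1}m\,e^{-(b-20a)m}\Big)\int\phi_J\,d\nu .
\]
The series converges because $b>20a$. For small $\varepsilon$ the factor in front of the last integral is less than $1$, and then $\mu_*$ is the unique ground state of $\phi_J+\psi$. This proves Main Result \ref{gas}.

\end{document}
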